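\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mathtools,amssymb}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bigO}{\mathcal{O}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{Contraction in Every Norm: Noise \texorpdfstring{\&}{and} Analytic Continuation}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
ARRIVAL and Simple Stochastic Games reduce to finding an approximate fixed point of a contraction whose factor is exponentially close to one, in the $\ell_1$-norm and the $\ell_\infty$-norm, respectively. Polynomial-time algorithms are now known for every fixed $\ell_p$-norm. They depend on the geometry of these norms, and the problem is open for general norms.

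We prove that a small amount of noise makes the problem tractable in \emph{every} norm. Let $f:\R^d\to[0,1]^d$ be non-expansive in some norm, and let $f_\sigma(x)=\E f(x+\sigma Z)$ for a standard Gaussian vector $Z$. Given access to $f_\sigma$, we find an $\epsilon$-approximate fixed point of $f_\sigma$ deterministically, in time polynomial in $d$, $\frac1\sigma$, $\log\frac1\epsilon$, and the distortion between the norm and $\ell_\infty$. In suitable coordinates, this distortion is at most $d$. The algorithm has no access to the norm, and its running time does not depend on a contraction factor.

The reason is that $f_\sigma$ has a holomorphic extension that almost does not expand imaginary parts. As a consequence, the fixed point of the discounted map is analytic in the logarithm of the discount, on a strip whose width does not shrink with the discount. It can therefore be extrapolated with exponentially small error.

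As applications, we solve noisy piecewise linear networks of any depth, as well as noise-free one-layer contractions whose fixed point is at inverse-polynomial distance from the breakpoints. The general noise-free problem remains open.
\end{abstract}

\section{Introduction}

A function $f:\R^d\to\R^d$ is non-expansive with respect to a norm $\norm{\cdot}$ if $\norm{f(x)-f(y)}\le\norm{x-y}$ for all $x,y$. It is a $(1-\gamma)$-contraction if the right-hand side can be multiplied by $1-\gamma$. The task is to find an $\epsilon$-approximate fixed point, that is, a point $x$ with $\norm{f(x)-x}\le\epsilon$. Banach's iteration~\cite{banach} and its variants do this in every norm, without knowing the norm, in a number of steps that is polynomial in $\frac1\gamma$ or in $\frac1\epsilon$. However, both $\gamma$ and $\epsilon$ are exponentially small in the reduction from Simple Stochastic Games (SSG) to $\ell_\infty$-contraction~\cite{condon} and in Haslebacher's reduction from ARRIVAL to $\ell_1$-contraction~\cite{haslebacher}.

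Running times polynomial in $d$ and $\log\frac1\epsilon$ have recently been achieved for every fixed $\ell_p$-norm (see Section~\ref{ssec:related}). These algorithms use quite different ideas for different values of $p$. This leaves a basic question: Are contractions easy because they contract, or because the $\ell_p$-norms are special?

We show that for noisy maps, no special property of the norm is needed. For $\sigma\in(0,1]$, define the \emph{noisy version} of $f$ by
\[
 f_\sigma(x)\coloneqq\E\, f(x+\sigma Z),\qquad Z\sim N(0,I_d).
\]
Suppose that $f:\R^d\to[0,1]^d$ is non-expansive in an unknown norm with $\norm{x}_\infty\le\norm{x}\le\Delta\norm{x}_\infty$. Our main result (Theorem~\ref{thm:noise}) is a deterministic algorithm that finds an $\epsilon$-approximate fixed point of $f_\sigma$ with
\[
 \bigO\left(\frac{d^{3/2}\Delta^2}{\sigma}\,\log^{5/2}\frac{2d\Delta}{\sigma\epsilon}\right)
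\]
evaluations of $f_\sigma$ and polynomial overhead. The bounded range can be replaced by the promise that $f_\sigma$ has a fixed point of bounded norm. We make no assumption on the symmetry, smoothness, or number of facets of the unit ball. For example, the theorem applies to the spectral norm, the trace norm, mixed norms, and norms that are hard to evaluate.

Note that noise need not create any contraction. It leaves affine maps unchanged, and it changes a piecewise affine map only by an exponentially small amount well inside each piece. Hence, $f_\sigma$ can be exponentially ill-conditioned, in directions that vary from place to place. The standard analysis of Newton's method then asks for a starting point that is exponentially close to the solution.

Our algorithm produces such starting points. It follows the solution $x(s)$ of the discounted equation $(1+e^{-s})x=f_\sigma(x)$ as $s$ grows. We prove that $x(s)$ extends to a bounded holomorphic function on a strip of inverse-polynomial width, even where the discount $e^{-s}$ is exponentially small. High-order extrapolation can therefore take a step of inverse-polynomial length with exponentially small error, and one Newton step restores the precision that was lost.

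The proof isolates a property that we call \emph{softness}: The map has a holomorphic extension that almost does not increase the norm of the imaginary part. The algorithm works for all soft maps (Theorem~\ref{thm:soft}), and Gaussian noise makes every non-expansive map soft. Since softness is preserved under composition, we also get polynomial-time algorithms for explicit networks with noise in each layer (Corollary~\ref{cor:networks}). For one-layer maps whose fixed point is well separated from the breakpoints, we can approximate the fixed point of the original, noise-free map (Corollary~\ref{cor:margin}).

Our results do not settle the question for all non-expansive maps. The running time is polynomial in $\frac1\sigma$ rather than $\log\frac1\sigma$. Moreover, the algorithm needs the values of $f_\sigma$ to polynomially many bits. These are available in closed form for the explicit maps above, but in general they cannot be obtained efficiently by sampling $f$.

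\subsection{Related Work}\label{ssec:related}

The Euclidean case was solved by Sikorski et al.~\cite{stw} with the ellipsoid method. Polynomial query bounds were proved by Chen et al.~\cite{cly} for $\ell_\infty$ and by Haslebacher et al.~\cite{hlsw} for all $\ell_p$-norms. Polynomial time was then achieved for even $p$ by Daskalakis et al.~\cite{dfz}, for $p=\infty$ by OpenAI~\cite{openai} (see Fearnley's exposition~\cite{fearnley}), for $p=1$ by Chen and Daskalakis~\cite{cd}, and for every fixed finite $p$ in~\cite{lp}. Fan and Kim~\cite{fk} gave a direct polynomial-time algorithm for ARRIVAL.

Much less is known beyond $\ell_p$. If the norm is replaced by a metric that is part of the input, the problem is $\mathsf{CLS}$-complete~\cite{dtz}. Anagnostides et al.~\cite{anag} use contraction in general norms as a source of hardness for equilibrium computation, and they also consider unknown norms.

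\paragraph*{Comparison of Techniques}

Following discounted fixed points goes back to Browder~\cite{browder}. The closest earlier work is that of Chen and Daskalakis~\cite{cd}, who use this homotopy in the $\ell_1$-norm to compute a concentrated distribution with $\E[f(X)-X]\approx0$. This can be read as a fixed point under a noise distribution that the algorithm constructs along the way. Their steps are taken towards the vertices of the $\ell_1$-ball, and they remove the noise by rescaling coordinates. In our setting, the noise is prescribed and the unit ball is unknown.

We also use classical ideas from two other areas. Fixed points and resolvents of holomorphic maps have been studied since Earle and Hamilton~\cite{eh}, see~\cite{rs}. High-order predictors with Newton correctors are standard in numerical continuation~\cite{ag}. Our contribution is to show that noise gives non-expansive maps in arbitrary \emph{real} norms the required holomorphic structure, and to derive a polynomial bound from it.

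\subsection{Outline}

Section~\ref{sec:prelim} fixes the model and introduces soft maps. In Section~\ref{sec:algo}, we prove that the discounted path of a soft map is analytic and give the algorithm. In Section~\ref{sec:noise}, we prove that noisy maps are soft and derive the applications.

\section{Preliminaries}\label{sec:prelim}

We write $|z|$ for the maximum norm of $z\in\C^d$, and $|A|$ for the induced norm of a matrix. The open polydisc with center $c$ and radius $r$ is $B(c,r)\coloneqq\{z\in\C^d:|z-c|<r\}$. Real and imaginary parts are taken coordinate-wise.

\subsection{Norms and Oracles}

Throughout, $\norm{\cdot}$ is a norm on $\R^d$ and $\Delta\ge1$ is an integer such that
\begin{equation}\label{eq:distortion}
 |x|\le\norm{x}\le\Delta|x|\qquad(\forall x\in\R^d).
\end{equation}
In the coordinates of an Auerbach basis, every norm satisfies this with $\Delta=d$. The terms non-expansive, contraction, and approximate fixed point always refer to $\norm{\cdot}$. Our algorithms are given $\Delta$ and nothing else about the norm.

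Access to a map $g:\R^d\to\R^d$ means the following: For a rational point $x$ and an integer $b$, we can obtain a rational vector within distance $2^{-b}$ of $g(x)$. Only real points are ever queried. Complex numbers appear in the analysis alone.

\subsection{Holomorphic Functions and Soft Maps}

We use Cauchy's estimates, Montel's theorem, and the following version of the Borel--Carath\'eodory inequality.

\begin{lemma}[Bounded Imaginary Part]\label{lem:bc}
Let $F:B(c,r)\to\C^d$ be holomorphic with $|\im F|\le b$. Then $|F(z)-F(c)|\le2b$ whenever $|z-c|\le r/2$.
\end{lemma}
\begin{proof}
Fix $z$ and a coordinate $k$, and write $\phi(\zeta)\coloneqq F_k(c+2\zeta(z-c))=\sum_jc_j\zeta^j$ for $|\zeta|<1$. For $j\ge1$ and $0<t<1$, we have
\[
 c_jt^j=\frac{i}{\pi}\int_0^{2\pi}\im\phi(te^{i\alpha})\,e^{-ij\alpha}\,d\alpha .
\]
Hence $|c_j|\le2b$, and $|\phi(\frac12)-\phi(0)|\le2b\sum_{j\ge1}2^{-j}=2b$.
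\end{proof}

\begin{definition}[Soft Map]
Let $\tau\in(0,1]$ and $\theta\in[0,1]$. A non-expansive map $g:\R^d\to\R^d$ is \emph{$(\tau,\theta)$-soft} if it extends holomorphically to the tube $\{z\in\C^d:\norm{\im z}<\tau\}$, and the extension satisfies
\[
 \norm{\im g(z)}\le(1+\theta)\norm{\im z}.
\]
\end{definition}

A soft map stays soft if we decrease $\tau$ or increase $\theta$.

\begin{lemma}[Second Derivatives]\label{lem:second}
If $g$ is $(\tau,\theta)$-soft, then $|D^2g(x)[u,v]|\le64\Delta^2/\tau$ for all $x,u,v\in\R^d$ with $|u|,|v|\le1$.
\end{lemma}
\begin{proof}
The polydisc $B(x,\tau/\Delta)$ lies in the tube, and $|\im g|\le2\tau$ on it. By Lemma~\ref{lem:bc}, $|g(z)-g(x)|\le4\tau$ for $|z-x|\le\tau/(2\Delta)$. Now apply Cauchy's estimate to $(\alpha,\beta)\mapsto g(x+\alpha u+\beta v)-g(x)$, with both radii equal to $\tau/(4\Delta)$.
\end{proof}

\section{An Algorithm for Soft Maps}\label{sec:algo}

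In this section, $g$ is a $(\tau,\theta)$-soft map that has a fixed point $x^\star$ with $\norm{x^\star}\le\Delta$. By~\eqref{eq:distortion}, any fixed point in $[-1,1]^d$ qualifies.

\subsection{The Discounted Path}

\begin{definition}[Resolvent and Discounted Path]
For $\lambda>0$ and $a\in\R^d$, let $R_\lambda(a)$ be the solution $z\in\R^d$ of
\[
 (1+\lambda)z=g(z)+\lambda a .
\]
We call $R_\lambda$ the resolvent of $g$. The discounted path is $x(s)\coloneqq R_{e^{-s}}(0)$ for $s\in\R$.
\end{definition}

The solution exists and is unique because $z\mapsto(g(z)+\lambda a)/(1+\lambda)$ is a contraction. The path starts near the origin and ends at approximate fixed points.

\begin{lemma}[Ends of the Path]\label{lem:ends}
For all $s\in\R$, we have $\norm{x(s)}\le2\Delta\min\{1,e^s\}$ and $\norm{g(x(s))-x(s)}\le2\Delta e^{-s}$.
\end{lemma}
\begin{proof}
Write $x=x(s)$ and $\lambda=e^{-s}$. From $(1+\lambda)(x-x^\star)=g(x)-g(x^\star)-\lambda x^\star$, we get $\norm{x-x^\star}\le\norm{x^\star}\le\Delta$. Thus, $\norm{x}\le2\Delta$ and $\norm{g(x)-x}\le2\norm{x-x^\star}\le2\Delta$. Combining each of these bounds with $g(x)-x=\lambda x$ gives the remaining claims.
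\end{proof}

\subsection{Extending the Path to the Complex Plane}

The Jacobian of the equation for $x(s)$ can have an inverse of size $e^s$. The implicit function theorem therefore guarantees only an exponentially small radius of convergence. The next lemma is where softness does better: Its radius does not depend on $\lambda$.

\begin{lemma}[Holomorphic Resolvent]\label{lem:resolvent}
Let $\lambda>0$ with $\lambda\ge2\theta$, and let $r\coloneqq\tau/(4\Delta)$. Then $R_\lambda$ has a holomorphic extension to $B(0,r)$ that satisfies $|R_\lambda(a)-R_\lambda(0)|\le2\tau$.
\end{lemma}
\begin{proof}
For $a\in B(0,2r)$, define
\[
 G_0(a)\coloneqq0,\qquad G_{k+1}(a)\coloneqq\frac{g(G_k(a))+\lambda a}{1+\lambda}.
\]
We claim that each $G_k$ is well-defined and holomorphic, with $\norm{\im G_k(a)}\le2\norm{\im a}$. This is clear for $k=0$. Suppose that it holds for $k$. Since $\norm{\im a}\le\Delta|a|<\tau/2$, the point $G_k(a)$ lies in the tube. Thus, $G_{k+1}$ is well-defined and holomorphic, and softness gives
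\[
 \norm{\im G_{k+1}(a)}\le\frac{2(1+\theta)+\lambda}{1+\lambda}\norm{\im a}\le2\norm{\im a}.
\]
This proves the claim.

In particular, $|\im G_k|\le\tau$ on $B(0,2r)$. By Lemma~\ref{lem:bc}, we have $|G_k(a)-G_k(0)|\le2\tau$ on $B(0,r)$. For real $a$, Banach's theorem gives $G_k(a)\to R_\lambda(a)$. Hence, the sequence $G_k(0)$ is bounded, and the functions $G_k$ are uniformly bounded on $B(0,r)$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic function. This limit agrees with $R_\lambda$ at real points and inherits the bound.
\end{proof}

To move from one discount to a nearby one, we only need to solve a well-conditioned equation in the resolvent.

\begin{lemma}[Analyticity of the Path]\label{lem:path}
Let $w\coloneqq\tau/(64\Delta^2)$, and let $s_0\in\R$ satisfy $e^{-s_0}\ge2\theta$. Then $x$ has a holomorphic extension to the disc $|s-s_0|<w$ with $|x(s)|\le4\Delta$. In particular,
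\[
 |x^{(n)}(s_0)|\le4\Delta\,\frac{n!}{w^n}\qquad(\forall n\ge0).
\]
\end{lemma}
\begin{proof}
Let $\lambda_0\coloneqq e^{-s_0}$, and let $R$ be the extension of $R_{\lambda_0}$ from Lemma~\ref{lem:resolvent}. Cauchy's estimate gives $|DR|\le2\tau/(r/2)=16\Delta$ on $B(0,r/2)$. For $s$ in the disc, put $c(s)\coloneqq1-e^{s_0-s}$, so that $|c(s)|\le2|s-s_0|<\tau/(32\Delta^2)$. Consider the map
\[
 H_s(z)\coloneqq R(c(s)z)\qquad\text{on}\qquad Q\coloneqq\{z\in\C^d:|z|\le4\Delta\}.
\]
It is well-defined because $|c(s)z|<\tau/(8\Delta)=r/2$. It maps $Q$ to itself because $|R(0)|+2\tau\le4\Delta$ by Lemma~\ref{lem:ends}. Its Lipschitz constant in $|\cdot|$ is at most $16\Delta|c(s)|\le\frac12$.

The iterates of $H_s$ starting from $0$ are holomorphic in $s$. They converge, uniformly in $s$, to the fixed point $z(s)\in Q$ of $H_s$. Hence, $z(s)$ is holomorphic. For real $s$, all iterates are real, and so is $z(s)$. The definition of the resolvent then yields
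\[
 (1+\lambda_0)z(s)=g(z(s))+\lambda_0c(s)z(s).
\]
Since $\lambda_0c(s)=\lambda_0-e^{-s}$, this says that $z(s)=x(s)$. The bound on the derivatives is Cauchy's estimate.
\end{proof}

\subsection{Following the Path}

Let $\epsilon\in(0,1]$ and $\tau$ be rational, and assume $\theta\le\epsilon/(22\Delta)$. Choose a rational $s^\star$ with
\[
 \frac{\epsilon}{11\Delta}\le e^{-s^\star}\le\frac{\epsilon}{4\Delta}.
\]
Then Lemma~\ref{lem:path} applies at every real point up to $s^\star$. Let $M=2^\ell$ be the smallest power of two with $M\ge\max\{d,\,64\Delta^2/\tau,\,11\Delta^2/\epsilon\}$. Note that $M\ge64\Delta$. We set
\[
 n\coloneqq5\ell,\qquad h\coloneqq\frac{w}{4n},\qquad\rho\coloneqq2M^{-9},\qquad N\coloneqq\left\lceil\frac{s^\star+15\ell}{h}\right\rceil,
\]
and we use the grid $s_k\coloneqq s^\star-(N-k)h$. The point $x(s_k)$ is the zero of
\[
 F_k(z)\coloneqq(1+e^{-s_k})z-g(z).
\]
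Algorithm~\ref{algo} computes approximations $x_k$ of these points. We call $x_k$ \emph{accurate} if $|x_k-x(s_k)|\le M^{-14}$.

\begin{algorithm}
\DontPrintSemicolon
\caption{Each iteration extrapolates from the previous $n$ points and then takes one Newton step.}\label{algo}
$x_k\gets0$ for $k=-n+1,\dots,0$\;
\For{$k=1,\dots,N$}{
 $y\gets\sum_{j=1}^n(-1)^{j+1}\binom nj x_{k-j}$\tcp*{Prediction}
 compute $v_0$ with $|v_0-F_k(y)|\le\rho^2$\;
 compute $v_j$ with $|v_j-F_k(y+\rho e_j)|\le\rho^2$ for $j=1,\dots,d$\;
 $A\gets$ the matrix with columns $(v_j-v_0)/\rho$\;
 $x_k\gets y-A^{-1}v_0$, rounded to multiples of $\rho^2$\tcp*{Correction}
}
\KwRet{$x_N$}
\end{algorithm}

\begin{lemma}[Prediction]\label{lem:predict}
If $x_{k-n},\dots,x_{k-1}$ are accurate, then the point $y$ in iteration $k$ satisfies $|y-x(s_k)|\le\rho$.
\end{lemma}
\begin{proof}
Applying the fundamental theorem of calculus $n$ times gives
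\[
 \sum_{j=0}^n(-1)^j\binom nj x(s_k-jh)=\int_{[0,h]^n}x^{(n)}(s_k-u_1-\dots-u_n)\,du .
\]
By Lemma~\ref{lem:path}, the right-hand side has maximum norm at most
\[
 4\Delta\left(\frac{nh}{w}\right)^n\le M\cdot4^{-n}=M^{-9}.
\]
This bounds the error of extrapolating from the exact points $x(s_{k-j})$. Using the points $x_{k-j}$ instead adds at most $2^nM^{-14}=M^{-9}$.
\end{proof}

\begin{lemma}[Correction]\label{lem:correct}
If $|y-x(s_k)|\le\rho$ in iteration $k$, then $A$ is invertible and $x_k$ is accurate.
\end{lemma}
\begin{proof}
Write $x=x(s_k)$, $\lambda=e^{-s_k}$, and $J=DF_k(x)=(1+\lambda)I-Dg(x)$. Since $g$ is non-expansive, $\norm{Jv}\ge\lambda\norm{v}$ for all $v\in\R^d$. Therefore,
\[
 |J^{-1}|\le\Delta/\lambda\le11\Delta^2/\epsilon\le M.
\]
By Lemma~\ref{lem:second}, $DF_k$ is $M$-Lipschitz in $|\cdot|$. The segment from $y$ to $y+\rho e_j$ stays within distance $2\rho$ of $x$. Thus, each column of $A-J$ has maximum norm at most $2M\rho+2\rho\le3M\rho$, and
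\[
 |A-J|\le3dM\rho\le3M^2\rho\le\frac1{2M}.
\]
It follows that $A$ is invertible with $|A^{-1}|\le2M$.

For $y'\coloneqq y-A^{-1}v_0$, we have
\[
 A(y'-x)=(A-J)(y-x)-\big(F_k(y)-J(y-x)\big)-\big(v_0-F_k(y)\big).
\]
As $F_k(x)=0$, the three terms are bounded by $3M^2\rho^2$, $M\rho^2/2$, and $\rho^2$. Their sum is at most $4M^2\rho^2$, so $|y'-x|\le8M^3\rho^2$. After rounding, the error is at most $9M^3\rho^2=36M^{-15}\le M^{-14}$.
\end{proof}

\begin{theorem}[Soft Maps]\label{thm:soft}
Let $\norm{\cdot}$ be any norm satisfying~\eqref{eq:distortion}, and let $\epsilon\in(0,1]$. Suppose that $g$ is $(\tau,\frac{\epsilon}{22\Delta})$-soft and has a fixed point of norm at most $\Delta$. Then Algorithm~\ref{algo} returns an $\epsilon$-approximate fixed point of $g$. It evaluates $g$ at $\bigO(d\Delta^2\ell^2/\tau)$ points with $\bigO(\ell)$ bits of precision, where $\ell=\bigO(\log\frac{2d\Delta}{\tau\epsilon})$. The remaining work takes time polynomial in $d$, $\Delta$, $\frac1\tau$, and $\log\frac1\epsilon$.
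\end{theorem}
\begin{proof}
For $k\le0$, we have $s_k\le-15\ell$. Lemma~\ref{lem:ends} gives $|x(s_k)|\le2\Delta e^{-15\ell}\le M^{-14}$, so the initial points are accurate. By Lemmas~\ref{lem:predict} and~\ref{lem:correct} and induction, so is $x_N$. Since $s_N=s^\star$, another application of Lemma~\ref{lem:ends} yields
\[
 \norm{g(x_N)-x_N}\le2\Delta e^{-s^\star}+2\norm{x_N-x(s^\star)}\le\frac\epsilon2+2\Delta M^{-14}\le\epsilon .
\]
We have $s^\star\le\ell$, and hence $N=\bigO(\ell/h)=\bigO(\Delta^2\ell^2/\tau)$. Each iteration uses $d+1$ evaluations and solves one linear system. The coordinates of all query points are multiples of $\rho^2$ and have size $\bigO(\Delta)$. Also, $e^{-s_k}\le M^{\bigO(1)}$. Thus, it suffices to compute $g$ and $e^{-s_k}$ to $\bigO(\ell)$ bits, and each iteration takes polynomial time.
\end{proof}

\section{Noisy Maps are Soft}\label{sec:noise}

It remains to connect softness to noise. The Jacobian of $f_\sigma$ at a real point is an average of Jacobians of $f$. At a complex point, the weights of this average become complex. We show that close to $\R^d$, their real parts still form a probability distribution, up to an exponentially small error. Averaging preserves non-expansiveness in every norm, which is why the shape of the unit ball plays no role.

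\subsection{Gaussian Noise}

\begin{lemma}[Softness of Noisy Maps]\label{lem:gauss}
Let $f:\R^d\to\R^d$ be non-expansive, and let $\sigma,\theta\in(0,1]$. Then $f_\sigma$ is $(\tau,\theta)$-soft for
\[
 \tau\coloneqq\frac{\sigma}{\sqrt{d\ln(7/\theta)}} .
\]
\end{lemma}
\begin{proof}
As an average of non-expansive maps, $f_\sigma$ is non-expansive. For $z\in\C^d$, let $K(z)\coloneqq(2\pi\sigma^2)^{-d/2}\exp(-\sum_jz_j^2/(2\sigma^2))$. Since $f$ grows at most linearly,
\[
 f_\sigma(z)\coloneqq\int_{\R^d}f(u)K(z-u)\,du
\]
is an entire extension of $f_\sigma$. By Rademacher's theorem, $Df$ exists almost everywhere, and its operator norm with respect to $\norm{\cdot}$ is at most $1$. Integration by parts gives $Df_\sigma(z)=\int Df(u)K(z-u)\,du$.

Now let $z=x+iy$ with $0<\norm{y}<\tau$, and put $a\coloneqq\norm{y}_2/\sigma$. By~\eqref{eq:distortion},
\[
 a\le\frac{\sqrt d\,\tau}{\sigma}=\frac1{\sqrt{\ln(7/\theta)}}\le1 .
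\]
Substituting $u=x+\sigma Z$ and taking real parts, we obtain
\[
 \re Df_\sigma(x+iy)=e^{a^2/2}\,\E\big[Df(x+\sigma Z)\cos(\langle Z,y\rangle/\sigma)\big].
\]
The variable $\langle Z,y\rangle/\sigma$ is distributed as $aW$ with $W\sim N(0,1)$. We have $\E\cos(aW)=e^{-a^2/2}$, and $\cos(aW)$ is non-negative unless $|W|>\pi/(2a)$. Hence, the operator norm of $\re Df_\sigma(x+iy)$ is at most
\begin{align*}
 e^{a^2/2}\,\E|\cos(aW)|
 &\le e^{a^2/2}\Big(\E\cos(aW)+2\Pr\big[|W|>\tfrac{\pi}{2a}\big]\Big)\\
 &\le1+4e^{1/2}e^{-\pi^2/(8a^2)}\\
 &\le1+7e^{-1/a^2}\le1+\theta .
\end{align*}
Finally, $f_\sigma(x)$ is real, so
\[
 \im f_\sigma(x+iy)=\int_0^1\re Df_\sigma(x+ity)\,y\,dt .
\]
Taking norms gives $\norm{\im f_\sigma(x+iy)}\le(1+\theta)\norm{y}$.
\end{proof}

\begin{theorem}[Noisy Maps in Every Norm]\label{thm:noise}
Let $f:\R^d\to\R^d$ be non-expansive with respect to any norm satisfying~\eqref{eq:distortion}, and let $\sigma,\epsilon\in(0,1]$. Suppose that $f$ maps into $[0,1]^d$ or, more generally, that $f_\sigma$ has a fixed point of norm at most $\Delta$. Given $d,\Delta,\sigma,\epsilon$ and access to $f_\sigma$, one can deterministically find an $\epsilon$-approximate fixed point of $f_\sigma$ with
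\[
 \bigO\big(d^{3/2}\Delta^2\sigma^{-1}L^{5/2}\big)
\]
evaluations to $\bigO(L)$ bits, where $L\coloneqq\log\frac{2d\Delta}{\sigma\epsilon}$. The running time is polynomial in $d$, $\Delta$, $\frac1\sigma$, and $\log\frac1\epsilon$.
\end{theorem}
\begin{proof}
If $f$ maps into $[0,1]^d$, then so does $f_\sigma$, and Brouwer's theorem provides a fixed point of norm at most $\Delta$. Apply Lemma~\ref{lem:gauss} with $\theta=\epsilon/(22\Delta)$, and round $\tau$ down to a power of two. Then $1/\tau=\bigO(\sqrt{dL}/\sigma)$, and the claim follows from Theorem~\ref{thm:soft}.
\end{proof}

The hypothesis can also be stated without mentioning a norm. Suppose that $f$ is Lipschitz and that $|P|\le\Delta$ for every finite product $P$ of Jacobians of $f$, taken at arbitrary points. Following Rota and Strang~\cite{rota}, define $\norm{x}\coloneqq\sup_P|Px|$, where the empty product is included. This norm satisfies~\eqref{eq:distortion}, and $f$ is non-expansive with respect to it.

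\subsection{Explicit Maps}

We now turn to maps for which no oracle is needed. A \emph{layer} is a map $f:\R^d\to\R^d$ of the form
\[
 f(x)=Cx+b+\sum_{j=1}^m v_j\max\{0,\langle a_j,x\rangle+c_j\},
\]
given by rational data with $a_j\ne0$. For example, the Bellman operator of an SSG with out-degree two is a layer. Let $\Phi$ and $\varphi$ denote the standard normal distribution function and density. For $W\sim N(0,1)$ and $t>0$, we have
\[
 \E\max\{0,u+tW\}=u\,\Phi(u/t)+t\,\varphi(u/t).
\]
Thus, the noisy version of a layer can be evaluated in time polynomial in the input size and the number of requested bits.

\begin{corollary}[Noisy Networks]\label{cor:networks}
Let $f^{(1)},\dots,f^{(k)}$ be layers that are non-expansive with respect to a common norm satisfying~\eqref{eq:distortion}. Suppose that $g\coloneqq f^{(k)}_\sigma\circ\dots\circ f^{(1)}_\sigma$ has a fixed point of norm at most $\Delta$. Then an $\epsilon$-approximate fixed point of $g$ can be found in time polynomial in the input size, $\Delta$, $\frac1\sigma$, and $\log\frac1\epsilon$.
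\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:gauss} to each layer with $\theta=\epsilon/(44k\Delta)$. We have $(1+\theta)^k\le1+2k\theta\le2$. Hence, a point with $\norm{\im z}<\tau/2$ stays inside the tube of width $\tau$ as it passes through the layers, and $g$ is $(\frac\tau2,\frac{\epsilon}{22\Delta})$-soft. Errors made while evaluating the layers only add up in $\norm{\cdot}$, so $g$ can be evaluated in polynomial time. Now use Theorem~\ref{thm:soft}.
\end{proof}

Noise can also be added by the algorithm, as a tool for solving a noise-free instance. For this, it suffices that the map is affine near its fixed point. It may have exponentially many pieces elsewhere.

\begin{corollary}[Contractions with a Margin]\label{cor:margin}
Let $f$ be a layer that is a $(1-\gamma)$-contraction with respect to some norm satisfying~\eqref{eq:distortion}, with fixed point $x^\star\in[-1,1]^d$. Suppose that $f$ is affine on $\{x\in\R^d:|x-x^\star|\le r\}$. Given $\gamma,r,\epsilon\in(0,1]$ and $\Delta$, one can find a point $x$ with $\norm{x-x^\star}\le\epsilon$ in time polynomial in the input size, $\Delta$, $\frac1r$, $\log\frac1\gamma$, and $\log\frac1\epsilon$.
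\end{corollary}
\begin{proof}
Let $\sigma_0\coloneqq r/\sqrt{2\ln(2d\Delta/(\gamma\epsilon))}$, and choose a rational $\sigma\in[\sigma_0/2,\sigma_0]$. By the symmetry of $Z$, the event $\sigma|Z|\le r$ contributes nothing to $\E[f(x^\star+\sigma Z)-x^\star]$. Therefore,
\[
 \norm{f_\sigma(x^\star)-x^\star}
 \le\Delta\sigma\sum_{j=1}^d\E\big[|Z_j|\,\mathbf 1_{\{|Z_j|>r/\sigma\}}\big]
 \le d\Delta\,e^{-r^2/(2\sigma^2)}\le\frac{\gamma\epsilon}{2}.
\]
The map $f_\sigma$ is a $(1-\gamma)$-contraction, so its fixed point $y^\star$ satisfies $\norm{z-y^\star}\le\norm{f_\sigma(z)-z}/\gamma$ for all $z$. In particular, $\norm{x^\star-y^\star}\le\epsilon/2$ and $\norm{y^\star}\le2\Delta$. Apply Theorem~\ref{thm:noise} with $2\Delta$ in place of $\Delta$ and with accuracy $\gamma\epsilon/2$. Its output is within distance $\epsilon/2$ of $y^\star$, and hence within distance $\epsilon$ of $x^\star$.
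\end{proof}

Finally, every non-expansive map satisfies $\norm{f_\sigma(x)-f(x)}\le\sigma\Delta\sqrt d$. Improving the dependence on $\frac1\sigma$ in Theorem~\ref{thm:noise} to polylogarithmic would therefore solve all non-expansive layers with bounded range, in all norms of polynomial distortion and without any margin. We leave this open.

\begin{thebibliography}{99}
\bibitem{ag} E.~L. Allgower and K.~Georg. \emph{Numerical Continuation Methods: An Introduction}. Springer, 1990.
\bibitem{anag} I.~Anagnostides, C.~Daskalakis, G.~Farina, N.~Golowich, T.~Sandholm, and B.~H. Zhang. On the complexity of correlated equilibria beyond normal-form games. arXiv:2605.17665, 2026.
\bibitem{banach} S.~Banach. Sur les op\'erations dans les ensembles abstraits et leur application aux \'equations int\'egrales. \emph{Fundamenta Mathematicae}, 3:133--181, 1922.
\bibitem{browder} F.~E. Browder. Convergence of approximants to fixed points of nonexpansive nonlinear mappings in Banach spaces. \emph{Archive for Rational Mechanics and Analysis}, 24:82--90, 1967.
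\bibitem{cd} F.~Chen and C.~Daskalakis. Computing fixed points of $\ell_1$-contractions in polynomial time. arXiv:2612.23939, 2026.
\bibitem{cly} X.~Chen, Y.~Li, and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. In \emph{STOC}, 2024.
\bibitem{condon} A.~Condon. The complexity of stochastic games. \emph{Information and Computation}, 96(2):203--224, 1992.
\bibitem{dfz} C.~Daskalakis, G.~Farina, and B.~H. Zhang. Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$. arXiv:2607.23863, 2026.
\bibitem{dtz} C.~Daskalakis, C.~Tzamos, and M.~Zampetakis. A converse to Banach's fixed point theorem and its CLS-completeness. In \emph{STOC}, 2018.
\bibitem{eh} C.~J. Earle and R.~S. Hamilton. A fixed point theorem for holomorphic mappings. In \emph{Global Analysis}, Proceedings of Symposia in Pure Mathematics 16, pages 61--65, 1970.
\bibitem{fk} C.~Fan and J.~Kim. A polynomial-time algorithm for ARRIVAL. arXiv:2611.33785, 2026.
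\bibitem{fearnley} J.~Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.
\bibitem{haslebacher} S.~Haslebacher. ARRIVAL: Recursive framework \& $\ell_1$-contraction. In \emph{ICALP}, 2025. arXiv:2502.06477.
\bibitem{hlsw} S.~Haslebacher, J.~Lill, P.~Schnider, and S.~Weber. Query-efficient fixpoints of $\ell_p$-contractions. In \emph{FOCS}, 2025.
\bibitem{openai} OpenAI. Strongly polynomial linear programming. Preprint, 2026.
\bibitem{lp} Polynomial-time fixed-point computation in every fixed $\ell_p$ norm. arXiv:2612.20066, 2026.
\bibitem{rs} S.~Reich and D.~Shoikhet. \emph{Nonlinear Semigroups, Fixed Points, and Geometry of Domains in Banach Spaces}. Imperial College Press, 2005.
\bibitem{rota} G.-C. Rota and G.~Strang. A note on the joint spectral radius. \emph{Indagationes Mathematicae}, 22:379--381, 1960.
\bibitem{stw} K.~Sikorski, C.~W. Tsay, and H.~Wo\'zniakowski. An ellipsoid algorithm for the computation of fixed points. \emph{Journal of Complexity}, 9(1):181--200, 1993.
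\end{thebibliography}

\end{document}
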